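\documentclass[11pt]{amsart}

\usepackage{amssymb,amsthm,amsmath}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\theoremstyle{definition}
\newtheorem{mydef}[prop]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\F{\mathbb{F}}
\newcommand\A{\mathbb{A}}
\newcommand\cA{\mathcal{A}}
\newcommand\cB{\mathcal{B}}
\newcommand\cE{\mathcal{E}}
\newcommand\cK{\mathcal{K}}
\newcommand\cZ{\mathcal{Z}}
\newcommand\fg{\mathfrak{g}}
\newcommand\fh{\mathfrak{h}}
\newcommand\fl{\mathfrak{l}}
\newcommand\fm{\mathfrak{m}}
\newcommand\fn{\mathfrak{n}}
\newcommand\fp{\mathfrak{p}}
\newcommand\fs{\mathfrak{s}}
\newcommand\fd{\mathfrak{d}}
\newcommand\lmin{\lambda_{\min}}
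\newcommand\lmax{\lambda_{\max}}

\begin{document}
\title[Dimension of exceptional sets and invariant measures]{The dimension of exceptional sets and invariant measures in compact homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Homogeneous dynamics, Hausdorff dimension, Open dynamics, Entropy, Exact dimensionality}
\subjclass[2020]{Primary: 37A17, Secondary: 37C45, 37A35}

\begin{abstract}
We study the dimension of invariant measures and invariant sets of a diagonalizable flow on a compact quotient of a simple Lie group. We show that an ergodic measure of positive entropy is either carried by an orbit of a proper algebraic subgroup, or is exact dimensional of dimension
$$\delta^++\delta^-+\dim H^0,$$
where $\delta^\pm$ are its unstable and stable dimensions and $H^0$ is the centralizer of the flow. No invariance under $H^0$ is assumed. For flows with one positive exponent this gives the exact Hausdorff dimension of the set of trajectories missing an arbitrary open set, provided that its entropy exceeds what such orbits can carry. For several classes of lattices this threshold is zero.
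\end{abstract}

\maketitle

\section{Introduction}

A basic problem of open dynamics is to find the size of the set of trajectories that never fall into a given hole. We consider it in homogeneous spaces, for holes of any size and shape. Let $G$ be a connected noncompact simple Lie group with finite center, $\Gamma$ a uniform lattice in $G$, and $X=G/\Gamma$. Dimensions are taken with respect to a Riemannian metric. Let $g_t=\exp(tZ)$, where $\ad Z$ is nonzero and diagonalizable over $\R$, and put $a=g_1$. We write $\fg_\chi$ for the eigenspace of $\ad Z$ with eigenvalue (or \emph{weight}) $\chi$, and set
$$\fh^+=\bigoplus_{\chi>0}\fg_\chi,\qquad \fh^0=\fg_0,\qquad \fh^-=\bigoplus_{\chi<0}\fg_\chi .$$
These are the Lie algebras of the unstable subgroup $H^+$, the centralizer $H^0$ of the flow, and the stable subgroup $H^-$. Let $\lmin$ and $\lmax$ be the least and the greatest positive weight.

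For an open set $U\subset X$ we consider the exceptional sets
\begin{align*}
K(U)&=\{x\in X: g_tx\notin U\text{ for all }t\in\R\},\\
E(U)&=\{x\in X: g_tx\text{ has no limit point in }U\text{ as }t\to+\infty\}.
\end{align*}
Every closed invariant set has the form $K(U)$. So the problem for arbitrary holes is a problem about all invariant sets, and hence about all invariant measures. We single out those that come from a smaller group.

\begin{mydef}
An $a$-invariant ergodic probability measure on $X$ is \emph{confined} if it gives full measure to a single orbit of a proper algebraic subgroup of $G$ containing $\{g_t\}$. We let $h_*$ be the supremum of the entropies of confined measures, with $h_*=0$ if there are none.
\end{mydef}

Algebraic notions in $G$ refer to the adjoint representation. The orbit is not required to be closed.

For an ergodic measure $\mu$ let $\delta^+$ and $\delta^-$ be the pointwise dimensions of its conditional measures along $H^+$ and $H^-$. They exist and are constant by the work of Ledrappier and Young \cite{LY}. Our main result says that positive entropy forces the remaining, neutral, directions to have full dimension.

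\begin{thm}\label{thm:main}
Let $\mu$ be an $a$-invariant ergodic probability measure on $X$ which has positive entropy and is not confined. Then for $\mu$-almost every $x$,
$$\lim_{r\to0}\frac{\log\mu(B(x,r))}{\log r}=\delta^++\delta^-+\dim H^0 .$$
\end{thm}

We apply this to exceptional sets. Let $h(U)$ be the topological entropy of $a$ on $K(U)$, and let $h_{\rm top}=\sum_{\chi>0}\chi\dim\fg_\chi$ be that of $a$ on $X$. We write $\dim_H$ and $\dim_B$ for Hausdorff and box dimension.

\begin{thm}\label{thm:sets}
Assume that $\lmin=\lmax=\lambda$. For every open set $U$ with $h(U)>h_*$ we have
\begin{align*}
\dim_HK(U)=\dim_BK(U)&=\dim H^0+\frac{2h(U)}{\lambda},\\
\dim_HE(U)&=\dim X-\frac{h_{\rm top}-h(U)}{\lambda}.
\end{align*}
The same holds if $K(U)$ and $E(U)$ are defined using only integer times.
\end{thm}

The threshold $h_*$ is controlled as follows.

\begin{prop}\label{prop:threshold}
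We always have $h_*\le h_{\rm top}-\lmin$. If every subgroup of $\Gamma$ is Zariski dense or virtually abelian, then $h_*=0$.
\end{prop}

The last condition holds for closed hyperbolic surfaces, and for closed hyperbolic three-manifolds with no nonelementary Fuchsian subgroup. It also holds for the uniform lattices in $SL_p(\R)$ that come from central division algebras of prime degree $p$ over $\mathbb Q$, see \cite{GG}. Thus \emph{every} closed invariant set of entropy $h>0$ has dimension
\begin{itemize}
\item $1+2h$ for the time-one map of the geodesic flow on such a surface,
\item $2+2h$ for the frame flow on such a three-manifold,
\item $4+2h/3$ for ${\rm diag}(e^t,e^t,e^{-2t})$ on such a quotient of $SL_3(\R)$.
\end{itemize}
Both hypotheses of Theorem~\ref{thm:main} are needed. A measure on a closed geodesic of a three-manifold with rational rotation angle gives an example of dimension at most $1$. The frames tangent to a closed totally geodesic surface carry a measure of entropy $1$ and dimension $3$.

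Kadyrov \cite{Kad} used exponential mixing to bound the dimension of the set of trajectories missing a small ball. Kleinbock and Mirzadeh \cite{KM1,KM2} obtained upper bounds for more general holes and for noncompact spaces. Asymptotic formulas for shrinking holes appear in \cite{Hen,FP,Sim}. For an ergodic measure of a $C^2$ diffeomorphism, Ledrappier and Young \cite[Theorem~F]{LY} bounded the upper pointwise dimension by $\delta^++\delta^-$ plus the multiplicity of the zero exponent. Barreira, Pesin and Schmeling \cite{BPS} proved that the dimension exists and equals $\delta^++\delta^-$ when there is no zero exponent, which settled the Eckmann--Ruelle conjecture. In the presence of zero exponents, Ben Ovadia and Rodriguez Hertz \cite{BRH} proved the lower bound $\delta^++\delta^-$. In our setting these results leave a gap of size $\dim H^0$. Theorem~\ref{thm:main} shows that the dimension exists and lies at the top of this gap. We make no claim about nonuniform lattices, and we do not compute $\delta^\pm$ when $\lmin<\lmax$.

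The proof has two parts. The first adapts the high entropy method of Einsiedler and Katok \cite{EK}, in which two product structures of one measure produce invariance under a commutator. That method needs a higher rank action. Here the two product structures appear only after $\mu$ is magnified, and the commutators of $H^-$ and $H^+$ fill out $H^0$. This part requires the conditional measures to be Zariski dense in $H^\pm$. The second part shows that otherwise $\mu$ is confined. It borrows the use of heights to turn near-stabilizers into stabilizers from \cite{BG,EMV}, and its descent on dimension is in the spirit of \cite{LP}. Section~\ref{sec:aux} sets up the magnification. The two parts occupy \S\ref{sec:proof} and \S\ref{sec:structure}.

\section{Auxiliary results}\label{sec:aux}

Throughout, $\mu$ is an $a$-invariant ergodic probability measure on $X$, $h$ is its entropy, and $\tilde\mu$ is its lift to $G$.

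For $\chi>0$ the space $\mathfrak c_\chi=\sum_{0<\chi'\le\chi}[\fg_{-\chi'},\fg_{\chi'}]$ is an ideal of $\fh^0$. Moreover $\fh^-\oplus\mathfrak c_{\lmax}\oplus\fh^+$ is an ideal of $\fg$, so $\mathfrak c_{\lmax}=\fh^0$. As $\fh^0$ is reductive, we can choose ideals $\fd_\chi$, possibly zero, with
$$\fh^0=\bigoplus_{\chi>0}\fd_\chi,\qquad \mathfrak c_\chi=\bigoplus_{0<\chi'\le\chi}\fd_{\chi'}.$$
Let $D_n$ act on $\fd_\chi$ as multiplication by $e^{-n\chi}$, and define $\kappa$ by $\det D_n=e^{-n\kappa}$.

Fix an inner product on $\fg$ for which the $\fg_\chi$, $\chi\ne0$, and the $\fd_\chi$ are orthogonal. Let $B^\pm(R)$ and $B^0(R)$ be the exponentials of the open balls of radius $R$ in $\fh^\pm$ and $\fh^0$. We scale the norm so that unit length is much smaller than the injectivity radii of $\exp$ and of $X$. Put
$$B_n^+=a^{-n}B^+(1)a^n,\qquad \cB_n=B^-(1)B^0(1)B_n^+ .$$

Let $\mu_x^\pm$ be the leafwise measures of $\mu$. These are Radon measures on $H^\pm$, defined up to a scalar, whose images under $u\mapsto ux$ give the conditional measures of $\mu$ on pieces of $H^\pm$-orbits. We use the following standard facts, and their analogues for $a^{-1}$. They hold on a set of full measure. For (F1)--(F3) see \cite[\S\S6--7]{EL}, and for (F4) see \cite{BK}.

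\begin{itemize}
\item[(F1)] We have $e\in\supp\mu_x^+$, $\mu_x^+\propto\mu^+_{ux}u$ and $\mu_{ax}^+\propto a\mu_x^+a^{-1}$.
\item[(F2)] We have $\mu_x^+(B_n^+)=e^{-nh+o(n)}$. In particular $\delta^\pm=h/\lambda$ if $\lmin=\lmax=\lambda$.
\item[(F3)] There is a measurable partition $\xi$ such that $\xi(x)\subset B^+(1)x$ is a neighborhood of $x$ in $H^+x$, and $a^{-1}\xi$ refines $\xi$. We write $\mu_x^\xi$ for its conditional measures.
\item[(F4)] Let $B(x,n,\varepsilon)$ be the Bowen ball of length $n$ and radius $\varepsilon$. The lower and upper limits of $-\frac1n\log\mu(B(x,n,\varepsilon))$ both increase to $h$ as $\varepsilon\to0$.
\end{itemize}
Note that $B(x,n,\varepsilon)\subset\cB_nx$ for small $\varepsilon$. The next lemma is a variant of an argument in \cite{EK}.

\begin{lem}\label{lem:support}
There are connected subgroups $P^\pm\subset H^\pm$, normalized by $\{g_t\}$, such that for almost every $x$ and every neighborhood $O$ of $e$ in $H^\pm$, the Zariski closure of $O\cap\supp\mu_x^\pm$ is $P^\pm$. They are nontrivial if $h>0$.
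\end{lem}

\begin{proof}
Fix a degree $k$. For $n\in\mathbb Z$ let $I_n(x)$ be the space of polynomials on $H^+$ of degree at most $k$, in exponential coordinates, that vanish on $B_n^+\cap\supp\mu_x^+$. It increases with $n$, while by (F1) the distribution of its dimension does not depend on $n$. So almost surely $I_n(x)=I(x)$ is independent of $n$, and $I(ax)=aI(x)$. The eigenvalues of $a$ are positive, so each of its orbits in a Grassmannian converges. By Poincar\'e recurrence $I(x)$ is fixed by $a$, and by ergodicity it is constant.

Hence all the Zariski closures in question equal one $\{g_t\}$-invariant variety $P^+$ containing $e$. By (F1), $P^+u=P^+$ for $\mu_x^+$-almost every $u$. So $P^+$ is an algebraic subgroup of $H^+$, and it is connected because $H^+$ is unipotent. The last assertion follows from (F2). The same argument gives $P^-$.
\end{proof}

We now magnify $\mu$ along $H^0$ and $H^+$, leaving $H^-$ at unit scale. On $\mathcal N=H^-\times\fh^0\times H^+$ define
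\begin{align*}
\Phi_n(v,Y,u)&=v\,\exp(D_nY)\,a^{-n}ua^n,\\
\Psi_n(v,Y,u)&=a^{-n}ua^n\,\exp(D_nY)\,v .
\end{align*}
Let $\cK(R)=B^-(R)\times\{\|Y\|<R\}\times B^+(R)$ and $Q_n(R)=\Phi_n(\cK(R))$. The sets $Q_n(R)$ decrease with $n$. For $x=g\Gamma$ let $\tau_{n,x}$ and $\tau'_{n,x}$ be the pullbacks of $\tilde\mu$ by $\Phi_n(\cdot)g$ and $\Psi_n(\cdot)g$. On any compact set they are well defined once $n$ is large. Finally, put
$$\beta(v,u)=\sum_{\chi>0}{\rm pr}_{\fd_\chi}\big[(\log v)_{-\chi},(\log u)_\chi\big],\qquad T(v,Y,u)=(v,Y+\beta(v,u),u).$$
The map $\beta$ is bilinear in $\log v$ and $\log u$, and its values span $\fh^0$.

\begin{prop}\label{prop:density}
For every $R$ there are $j$ and $R'$ such that for almost every $x$ the following hold as $n\to\infty$.
\begin{itemize}
\item[(a)] $\tau_{n,x}(\cK(R))=O\big(\tau_{n-j,x}(\cK(1))\big)$, with a constant depending on $x$.
\item[(b)] If $\phi,\psi\in C_c(H^-)$ and $f\in C_c(\fh^0\times H^+)$, and $\phi\otimes f$, $\psi\otimes f$ are supported in $\cK(R)$, then
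$$\mu_x^-(\psi)\,\tau_{n,x}(\phi\otimes f)-\mu_x^-(\phi)\,\tau_{n,x}(\psi\otimes f)=o\big(\tau_{n,x}(\cK(R'))\big).$$
\end{itemize}
\end{prop}

The proof rests on a comparison of the two charts.

\begin{lem}\label{lem:charts}
Uniformly on compact sets, $\Psi_n^{-1}\circ\Phi_n\to T$ and $\Phi_n^{-1}\circ\Psi_n\to T^{-1}$. For each $R$ there is $R'$ such that $Q_n(R)^{-1}$ and $Q_n(R)^2$ lie in $Q_n(R')$ for large $n$.
\end{lem}

\begin{proof}
Let $v$ and $u$ range over compact sets and put $w=\log u$. For large $n$ and $0\le s\le1$ we can write
$$v\exp(s\Ad(a^{-n})w)=u'(s)c(s)v'(s)\in H^+H^0H^-,$$
and $v'(s)\to v$, $c(s)\to e$ uniformly. Conjugating by $a^n$ shows that $a^nu'(1)a^{-n}\to u$. Taking logarithmic derivatives gives
$$c^{-1}\dot c=\sum_{\chi>0}e^{-n\chi}\big(\Ad(v')w_\chi\big)_0 .$$
Expand $\Ad(v')=\exp(\ad\log v')$. The linear term contributes $[(\log v')_{-\chi},w_\chi]\in\mathfrak c_\chi$. Every higher term is a sum of elements of the spaces $[\fg_{-\chi'},\fg_{\chi'}]$ with $0<\chi'<\chi$. Therefore $D_n^{-1}(c^{-1}\dot c)\to\beta(v,u)$. Since $H^0$ is locally the direct product of the groups $\exp\fd_\chi$, we may integrate in each factor separately and get $D_n^{-1}\log c(1)\to\beta(v,u)$.

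For the same reason $\exp(D_nY)\exp(D_nY')=\exp D_n(Y+Y'+o(1))$. Moving $\exp(D_nY)$ past $v$ or $a^{-n}ua^n$ changes $v$ or $u$ by $o(1)$. This proves the first limit, and taking inverses gives the second. The last assertion follows by reordering factors.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:density}]
Given $R$, choose $R^*$ and $n_0$ with $Q_n(R)^{-1}Q_n(R)\subset Q_n(R^*)$ for $n\ge n_0$. For finite measures $\sigma,\sigma'$ on $G$ and $s>0$ we have
\begin{equation}\label{eqn:maximal}
\sigma\big\{g:\sigma'(Q_n(R)g)>s\,\sigma(Q_n(R^*)g)\text{ for some }n\ge n_0\big\}\le\sigma'(G)/s .
\end{equation}
Indeed, select a maximal disjoint family of the sets $Q_n(R)g$ occurring here, in order of increasing $n$. The corresponding sets $Q_n(R^*)g$ cover the set on the left.

Let $O\subset G$ be open with $OO^{-1}\subset\cB_0$. It is enough to treat almost every $g\in O$. If $e^{-j\lmin}R^*\le1$, then $O\cap Q_n(R^*)g\subset Q_{n-j}(1)g$. So (a) follows from \eqref{eqn:maximal}, with $\sigma$ and $\sigma'$ the restrictions of $\tilde\mu$ to $O$ and $Q_0(R)O$.

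For (b) let $O'=B^-(R)O$, and choose $R_1\ge R$ with $B^-(R)B^-(1)\subset B^-(R_1)$. For $F\in C_c(G)$ let $\bar F$ be its conditional expectation given the coset $H^-g$, with respect to $\tilde\mu|_{O'}$. We claim that for almost every $g\in O$ and all $F$,
\begin{equation}\label{eqn:lebesgue}
\int_{O'\cap Q_n(R_1)g}|\bar F-\bar F(g)|\,d\tilde\mu=o\big(\tilde\mu(Q_n(R_1^*)g)\big).
\end{equation}
The images of the sets $Q_n(R_1)g$ in $H^-\backslash G$ shrink to a point. So the estimate holds with a continuous function on $H^-\backslash G$ in place of $\bar F$. It extends to $\bar F$ by $L^1$ approximation and \eqref{eqn:maximal}. A countable dense family of $F$ then gives the claim.

Take $F$ with $F(vg)=\phi(v)$ for $v\in H^-$. Then $\bar F(g)=c\,\mu_x^-(\phi)$, with $c$ independent of $\phi$. Let $f_n$ be the $H^-$-invariant function that equals $f(Y,u)$ at $\Phi_n(v,Y,u)g$ for $(Y,u)\in\supp f$, and vanishes elsewhere. Within $O'$ it is supported in $Q_n(R_1)g$. By uniform continuity of $F$ and by \eqref{eqn:lebesgue}, up to errors $o(\tilde\mu(Q_n(R_1^*)g))$ we have
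$$\tau_{n,x}(\phi\otimes f)\approx\int_{O'}Ff_n\,d\tilde\mu=\int_{O'}\bar Ff_n\,d\tilde\mu\approx c\,\mu_x^-(\phi)\int_{O'}f_n\,d\tilde\mu .$$
The same holds for $\psi$, and (b) follows with $R'=R_1^*$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Let $\pi:G\to H^-\backslash G$ be the projection, and let $\fp^\pm$ be the Lie algebra of $P^\pm$. The results of the introduction follow from the next two theorems.

\begin{thm}\label{thm:center}
Assume that $P^+=H^+$ and $P^-=H^-$. Then $\tilde\mu(\pi^{-1}A)=0$ for every Borel set $A\subset H^-\backslash G$ with $\dim_HA<\delta^++\dim H^0$.
\end{thm}

\begin{thm}\label{thm:structure}
Assume that $h>0$, and let $\fl$ be the Lie algebra generated by $\fp^+$ and $\fp^-$. Then $\fl$ is semisimple, $\fl\cap\fh^\pm=\fp^\pm$, and $\mu$ gives full measure to a single orbit of the normalizer $N_G(\fl)$.
\end{thm}

We first draw the consequences.

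\begin{proof}[Proof of Theorem~\ref{thm:main}]
The algebraic group $N_G(\fl)$ contains $\{g_t\}$, and $\mu$ is not confined. By Theorem~\ref{thm:structure}, $\fl$ is a nonzero ideal of $\fg$. So $\fl=\fg$ and $P^\pm=H^\pm$.

Let $\nu$ be the restriction of $\tilde\mu$ to a small open set. A finite measure vanishes on all sets of Hausdorff dimension less than $s$ if and only if its lower pointwise dimension is at least $s$ almost everywhere. So by Theorem~\ref{thm:center} the lower pointwise dimension of $\pi_*\nu$ is at least $\delta^++\dim H^0$. The conditional measures on the fibers of $\pi$ have dimension $\delta^-$. The lower pointwise dimension of a measure is at least the sum of those of its projection and its conditional measures \cite[Lemma~11.3.1]{LY}. This gives the lower bound. The upper bound is \cite[Theorem~F]{LY}, as quoted in the introduction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sets}]
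Write $K=K(U)$ and $E=E(U)$. By the variational principle, $K$ carries $a$-ergodic measures whose entropy $h>h_*$ is arbitrarily close to $h(U)$. They are not confined and have $\delta^\pm=h/\lambda$. Theorem~\ref{thm:main} gives the lower bound for $K$. Since $H^-K\subset E$, Theorem~\ref{thm:center} gives $\dim_HE\ge\dim H^-+\dim H^0+h/\lambda$. As $h_{\rm top}=\lambda\dim H^+$, this yields the lower bound for $E$.

Let $\epsilon>0$ and $r=e^{-\lambda n}$. For large $n$ the set $K=a^nK$ is covered by $e^{2n(h(U)+\epsilon)}$ sets $a^n\cB_{2n}x=B^-(r)B^0(1)B^+(r)a^nx$. Each is covered by $O(r^{-\dim H^0})$ balls of radius $r$. This gives the upper bound for $K$.

Next fix a small $\varepsilon$, and cover $K$ by at most $e^{k(h(U)+\epsilon)}$ open Bowen balls of radius $\varepsilon$ and some length $k$. Let $E'$ be the set of points whose forward $a$-orbit stays in their union. Then $E\subset\bigcup_ia^{-i}E'$. Following itineraries at multiples of $k$, we cover $E'$ by $O(e^{n(h(U)+\epsilon)})$ sets $\cB_nx$. Each is covered by $O(r^{-\dim H^--\dim H^0})$ balls of radius $r$. This gives the upper bound for $E$. The whole argument applies equally to integer times.
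\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:threshold}]
Let $\mu$ be confined to $Lx$, and choose a compact $C\subset L$ with $\mu(Cx)>2/3$. Since $H^+$ and $H^-$ generate $G$, we may assume, replacing $a$ by $a^{-1}$ if needed, that $L$ does not contain $H^+$. The set $Cx$ is covered by $O(J^n)$ Bowen balls of length $n$ and any fixed radius, where $J$ is the determinant of $\Ad(a)$ on ${\rm Lie}(L)\cap\fh^+$. By (F4), $h\le\log J\le h_{\rm top}-\lmin$.

Under the second hypothesis the stabilizer of $x$ in $L$ is virtually abelian. Abelian subgroups of a uniform lattice are finitely generated and undistorted \cite{BH}. So only polynomially many elements of this stabilizer lie within distance $O(n)$ of $e$. Each point of $Cx\cap a^{-n}Cx$ is $fx$ with $a^nfx=f'x$ and $f,f'\in C$, and it determines such an element $f'^{-1}a^nf$. Cut $C$ into finitely many small pieces. Points with the same element and the same two pieces lie in one Bowen ball of small radius. Thus a set of measure $1/3$ is covered by polynomially many Bowen balls, and $h=0$ by (F4).
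\end{proof}

The rest of this section proves Theorem~\ref{thm:center}. The main step is the following measure estimate.

\begin{prop}\label{prop:measure}
Assume that $P^\pm=H^\pm$. For every $R$ and almost every $g$,
$$\tilde\mu(Q_n(R)g)\le e^{-n(h+\kappa)+o(n)}.$$
\end{prop}

To prove it we identify the limits of the magnified measures.

\begin{lem}\label{lem:commutator}
Let $\nu^\pm$ be Radon measures on $H^\pm$ whose supports meet every neighborhood of $e$ in a Zariski dense subset of $H^\pm$. Let $\tau$ be a nonzero Radon measure on $\mathcal N$ with $\tau=\nu^-\otimes\sigma$ and $T_*\tau=\sigma'\otimes\nu^+$ for some measures $\sigma,\sigma'$. Then $\tau$ is a multiple of $\nu^-\otimes{\rm Leb}\otimes\nu^+$.
\end{lem}

\begin{proof}
The map $T$ preserves $v$ and $u$. So we can disintegrate $\sigma$ over $\nu^+$ and $\sigma'$ over $\nu^-$, obtaining nonzero Radon measures $\theta_u$ and $\theta_v'$ on $\fh^0$. For $\nu^-\otimes\nu^+$-almost every $(v,u)$, the measure $\theta_v'$ is the translate of $\theta_u$ by $\beta(v,u)$. By Fubini's theorem almost all $\theta_u$ are translates of one measure $\theta$. The closed group $\Sigma$ of translations preserving $\theta$ contains
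$$\beta(v,u)-\beta(v,u')-\beta(v',u)+\beta(v',u')$$
for almost every quadruple, and hence for every quadruple in the supports. Taking $v'=u'=e$ we get $\beta(v,u)\in\Sigma$ for $v\in\supp\nu^-$ and $u\in\supp\nu^+$. Thus $\Sigma$ contains arbitrarily small spanning subsets of $\fh^0$. So $\Sigma=\fh^0$, and $\theta$ is a multiple of Lebesgue measure.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:measure}]
Let $\zeta$ be a continuous nonincreasing function that is $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Normalize $\mu_x^\pm$ so that $\zeta(\|\log u\|)$ has integral $1$, and put
$$I(x)=-\log\int\zeta(\|\log aua^{-1}\|)\,d\mu_x^+(u)\ge0 .$$
By (F1) the Birkhoff sums of $I$ telescope, and (F2) then gives $\int I\,d\mu=h$. For a typical $x$ let
$$F(v,Y,u)=\zeta(\|\log v\|)\zeta(\|Y\|)\zeta(\|\log u\|),\qquad z_n=\tau_{n,x}(F).$$
Then
\begin{equation}\label{eqn:step}
z_{n+1}=\int F(v,D_1^{-1}Y,aua^{-1})\,d\tau_{n,x}\le z_n .
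\end{equation}

We apply Proposition~\ref{prop:density}(b) also to $a^{-1}$, with the same $D_n$. The magnified measure for $a^{-1}$ at the point $a^nx$ is exactly $\tau'_{n,x}$, because
$$u\exp(D_nY)\,a^nva^{-n}\cdot a^n=a^n\Psi_n(v,Y,u).$$
Fix $\eta>0$. By the theorems of Egorov and Lusin there is a compact set $\Omega$ of typical points, with $\mu(\Omega)>1-\eta$, on which $y\mapsto\mu_y^+$ is continuous and the convergence in (b) for $a^{-1}$ is uniform. We require the latter for each member of a countable dense family of test functions.

The upper pointwise dimension of $\mu$ is finite, so $z_N\ge z_0e^{-CN}$ for some $C=C(x)$ and all $N$. Hence $\sum_{j\le n\le N}\log(z_{n-j}/z_n)\le CjN$ for every $j$. It follows that the set
$$S=\big\{n: a^nx\in\Omega,\ \log(z_{n-j}/z_n)\le Cj2^j/\eta\text{ for }1\le j\le n\big\}$$
has lower density at least $1-2\eta$.

By Proposition~\ref{prop:density}(a), the measures $\tau_{n,x}/z_n$ are bounded on each compact set as $n\to\infty$ in $S$. Consider a subsequence of $S$ along which $\tau_{n,x}/z_n\to\tau$ vaguely and $a^nx\to y\in\Omega$. Then $\tau(F)=1$, and $\tau'_{n,x}/z_n\to T_*\tau$ by Lemma~\ref{lem:charts}. Part (b) at $x$ gives $\tau=\mu_x^-\otimes\sigma$. Part (b) for $a^{-1}$ at the points $a^nx$ gives $T_*\tau=\sigma'\otimes\mu_y^+$. By Lemmas~\ref{lem:support} and~\ref{lem:commutator}, $\tau$ is a multiple of $\mu_x^-\otimes{\rm Leb}\otimes\mu_y^+$. Now \eqref{eqn:step} shows that $z_{n+1}/z_n\to e^{-\kappa-I(y)}$. Since every subsequence has such a further subsequence,
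$$\log(z_n/z_{n+1})=\kappa+I(a^nx)+o(1)\qquad(n\to\infty,\ n\in S).$$
For $n\notin S$ the left side is nonnegative. By the ergodic theorem, for every $b>0$,
$$\liminf_{N\to\infty}-\frac1N\log z_N\ge\int\min(\kappa+I,b)\,d\mu-2\eta b .$$
Letting $\eta\to0$ and then $b\to\infty$ gives $z_N\le e^{-N(h+\kappa)+o(N)}$. Proposition~\ref{prop:density}(a) finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:center}]
Let $\nu$ be the restriction of $\tilde\mu$ to a small open set $O$, and let $\pi':G\to H^-H^0\backslash G$ be the projection. It embeds each coset $H^+g$ as an open set. Hence $\pi'_*\nu$ vanishes on sets of dimension less than $\delta^+$.

Fix $\epsilon>0$ and a large $R$, and put $n=\lceil\lmin^{-1}\log(1/r)\rceil$. By the last remark, (F4) and Proposition~\ref{prop:measure}, there is a set $\Omega\subset O$ of nearly full $\nu$-measure such that for $g\in\Omega$ and all small $r$,
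\begin{gather}
\pi'_*\nu(B(\pi'g,r))\le r^{\delta^+-\epsilon},\qquad \nu(\cB_ng)\ge e^{-nh}r^\epsilon,\label{eqn:egorov1}\\
\tilde\mu(Q_n(R)g)\le e^{-n(h+\kappa)}r^{-\epsilon}.\label{eqn:egorov2}
\end{gather}

Fix $g\in\Omega$ and let $A=\Omega\cap\pi^{-1}B(\pi g,r)$. Choose a maximal family of points $f_i\in A$ for which the sets $\pi'(B_n^+f_i)=\pi'(\cB_nf_i)$ are disjoint. These sets lie within $O(r)$ of $\pi'g$. By \eqref{eqn:egorov1} their number is $O(e^{nh}r^{\delta^+-2\epsilon})$.

Let $g'\in A$. By maximality $u'g'=vcuf_i$ for some $i$, some $u,u'\in B_n^+$, $v\in H^-$ and $c\in H^0$. Since $O$ is small, $v\in B^-(1)$ and $c\in B^0(1)$. Since $\pi(u'g')$ and $\pi(uf_i)$ are $O(r)$ apart, in fact $c\in B^0(Cr)$ for a constant $C$. Working in each factor $\exp\fd_\chi$, we cover $B^0(Cr)$ by $O(r^{\dim H^0}e^{n\kappa})$ sets $\{\exp(D_nY)c_k:\|Y\|<1\}$ with $c_k\in B^0(Cr)$. If $c$ lies in the $k$th set, then
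$$g'\in Q_n(1)^{-1}Q_n(2)\,c_kf_i .$$
If $R$ was chosen large enough, Lemma~\ref{lem:charts} shows that the set on the right is contained in $Q_n(R)g'$. So its measure is bounded by \eqref{eqn:egorov2}. Summing over $i$ and $k$ we obtain
$$\nu(A)=O\big(r^{\delta^++\dim H^0-3\epsilon}\big).$$
The theorem follows from the mass distribution principle, applied to $\pi_*(\nu|_\Omega)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:structure}}\label{sec:structure}

We will show that for almost every $g$ the subspace $\Ad(g^{-1})\fl$ is defined over $\overline{\mathbb Q}$. To do so we approximate it very well, at every scale, by algebraic subspaces built from elements of $\Gamma$.

If $\fg=\mathfrak{sl}_2(\R)$, then $P^\pm=H^\pm$ and there is nothing to prove. Otherwise $\fg$ has a basis in which the structure constants and the entries of $\Ad\Gamma$ lie in a real number field $\Bbbk$. This is a consequence of Weil's local rigidity \cite[Theorem~7.67]{Rag}. \emph{Height} will mean logarithmic Weil height in this basis; for a subspace we use Pl\"ucker coordinates. Recall Liouville's inequality: a nonzero algebraic number $\alpha$ of degree $k$ and height $b$ satisfies $\big|\log|\alpha|\big|\le kb$. Replacing $a$ by $a^{-1}$ if necessary, we assume
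\begin{equation}\label{eqn:wlog}
\dim\fp^+\ge\dim\fp^- .
\end{equation}

Let $\rho$ be the representation of $G$ on $W=(\bigwedge^{\dim H^+}\fg)^{\otimes k}$. Let $w^\pm\in W$ be the $k$th tensor power of a vector $w_0^\pm$ representing $\fh^\mp$. The stabilizer of the line $\R w^\pm$ is $H^\mp H^0$. Put
$$V^\pm={\rm span}\,P^\pm w^\pm,\qquad V=(V^+,V^-),$$
and let $\fs\subset\fg$ be the Lie algebra of the stabilizer of $V$. It contains $Z$, so it is \emph{graded}, that is, a sum of weight spaces. We write $d$ for distances in Grassmannians and their products.

The orbit $H^\pm w_0^\pm$ is free and lies in an affine hyperplane missing $0$. Orbits of unipotent groups are Zariski closed. So if $k$ is large, $P^\pm w_0^\pm$ is cut out in that hyperplane by forms of degree $k$. We fix such a $k$. Then $u\in H^\pm$ and $uw^\pm\in V^\pm$ imply $u\in P^\pm$, so that
\begin{equation}\label{eqn:stab}
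\fs\cap\fh^\pm\subset\fp^\pm .
\end{equation}

We need four lemmas. The first says that very few translates of $V$ occur.

\begin{lem}\label{lem:few}
For every $\eta>0$ there is a set $\Omega$ with $\mu(\Omega)>1-\eta$ such that for each bounded $\mathcal F\subset G$, the set $\{g^{-1}V:g\in\mathcal F,\ g\Gamma\in\Omega\}$ has box dimension zero.
\end{lem}

\begin{proof}
By symmetry it is enough to treat $V^+$. Let $q=\dim V^+$. Call a tuple $(u_1x,\dots,u_qx)\in\xi(x)^q$, with $u_i\in P^+$, \emph{spanning} if $\|u_1^{-1}w^+\wedge\dots\wedge u_q^{-1}w^+\|\ge\theta$. By Lemma~\ref{lem:support}, if $\theta>0$ is small, then for $x$ outside a set of measure less than $\eta/2$ the spanning tuples have $(\mu_x^\xi)^{\otimes q}$-measure at least $2\theta$.

By (F2), (F4) and Egorov's theorem there are sets $\Omega_0$, of measure arbitrarily close to $1$, with two properties. We have $\mu_y^\xi(B_n^+y)\le e^{-nh+o(n)}$ uniformly for $y\in\Omega_0$, and $\Omega_0$ is covered by $e^{nh+o(n)}$ sets $\cB_ny$. Choose $\Omega_0$ so large that $\mu_x^\xi(\Omega_0)\ge1-\theta/q$ outside a set of measure $\eta/2$. Let $\Omega$ be the complement of the two discarded sets.

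Cover the preimage of $\Omega_0$ in $B^+(1)\mathcal F$ by $e^{nh+o(n)}$ boxes $\cB_nf$. Let $g\in\mathcal F$ and $x=g\Gamma\in\Omega$. If $ug$ and $u'g$ lie in one box, with $u,u'\in H^+$, then $u'u^{-1}\in B^+_{n-O(1)}$. So each box accounts for a part of $\Omega_0$ of $\mu_x^\xi$-measure at most $e^{-nh+o(n)}$. The spanning tuples in $\Omega_0^q$ have measure at least $\theta$. Hence their lifts $(u_1g,\dots,u_qg)$ occupy at least $e^{qnh-o(n)}$ tuples of boxes, out of $e^{qnh+o(n)}$ in total.

For $f'\in\cB_nf$ the line $\R f'^{-1}w^+$ is within $O(e^{-n\lmin})$ of $\R f^{-1}w^+$. So a tuple of boxes occupied for $g$ determines $g^{-1}V^+$ up to $O(e^{-n\lmin})$. For a suitable constant $C$, a $Ce^{-n\lmin}$-separated set of subspaces $g^{-1}V^+$ therefore has at most $e^{o(n)}$ elements.
\end{proof}

Let $\mathcal L$ be the compact set of linear maps $\ell:\fp^+\to\C$ of norm $1$ that vanish on $[\fp^+,\fp^+]$ and on all weight spaces but one. We denote the remaining weight by $\chi(\ell)$. The map $u\mapsto\ell(\log u)$ is a homomorphism on $P^+$.

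\begin{lem}\label{lem:spread}
There is $c>0$ with the following property. For every $\eta>0$ there is a set $\Omega$ with $\mu(\Omega)>1-\eta$ such that for all large $m$, all $y\in\Omega$ and all $\ell\in\mathcal L$,
$$\mu_y^\xi\big\{uy\in\Omega: u\in P^+,\ |\ell(\log u)|\le e^{-\chi(\ell)m/2}\big\}\le e^{-cm}.$$
\end{lem}

\begin{proof}
Call an atom $\xi(x)$ \emph{good} if for every $\ell\in\mathcal L$, the distribution of $\ell(\log u)$ under $\mu_x^\xi$ gives each closed disc of radius $\theta$ mass at most $1-\theta$. Changing the base point only translates this distribution. By Lemma~\ref{lem:support} it is never a point mass. By compactness of $\mathcal L$ we can fix $\theta>0$ so that the good atoms have total measure more than $1/2$.

Fix an integer $J$ with $e^{-J\lmin}\le\theta/2$. Call an integer $j\in[0,m/2-J]$ a \emph{good time} for $z$ if $\xi(a^jz)$ is good. By the ergodic theorem, there is a set $\Omega$ of typical points with $\mu(\Omega)>1-\eta$, all of which have at least $m/5$ good times once $m$ is large.

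Let $A$ be the set in the statement. Consider an atom of $a^{-j}\xi$ in $\xi(y)$ for which $j$ is a good time. On those of its $a^{-j-J}\xi$-atoms that meet $A$ we have $e^{j\chi(\ell)}|\ell(\log u)|\le\theta$. So together they have relative measure at most $1-\theta$. By induction, the points of $A$ with at least $i$ good times in a given residue class modulo $J$ have measure at most $(1-\theta)^i$. Thus $\mu_y^\xi(A)\le J(1-\theta)^{m/(5J)}$.
\end{proof}

The next lemma depends on the compactness of $X$.

\begin{lem}\label{lem:reductive}
Let $\Lambda$ be a finite subset of a conjugate of $\Gamma$. Let $\cA\subset\End W$ be the unital algebra generated by $\rho(\Lambda)$, and let $\fm=\{Y\in\fg:d\rho(Y)\in\cA\}$. Then the trace form is nondegenerate on $\cA$, and the Killing form of $\fg$ is nondegenerate on $\fm$.
\end{lem}

\begin{proof}
View $\Ad\Lambda$ as a tuple. Its conjugacy class under $G$ is closed, since $\Gamma$ is discrete and cocompact. Let $L$ be the Zariski closure of the group it generates. Suppose that the unipotent radical of $L$ is nontrivial. By \cite{BT}, $L$ lies in a real parabolic subgroup whose unipotent radical contains that of $L$. The projection of the tuple to a Levi factor is then a limit of conjugates of the tuple. But it generates a group whose Zariski closure has smaller dimension than $L$, a contradiction.

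So $L$ is reductive. By Mostow's theorem \cite{Mos} there is an inner product on $\fg$ for which both $L$ and ${\rm Aut}(\fg)$ are closed under transposition. The algebra $\cA$ is spanned by the image of $L$. Hence $\cA$ and $\ad\fm$ are closed under transposition, and the lemma follows.
\end{proof}

\begin{lem}\label{lem:LU}
Over any extension field of $\R$, split $\End W=\cE^-\oplus\cE^0\oplus\cE^+$ by the sign of the weight. Let $\cA$ be a graded unital subalgebra. Suppose that $S=S'S''\in\cA$, where $S'\in\cE^-\oplus\cE^0$ is invertible and $S''\in1+\cE^+$. Then $S''\in\cA$.
\end{lem}

\begin{proof}
Let $(\cdot)_+$ be the projection to $\cE^+$. If $Y\in\cE^+$ and $(SY)_+=0$, then $S''Y$ lies in both $\cE^+$ and $\cE^-\oplus\cE^0$, so $Y=0$. Thus $Y\mapsto(SY)_+$ is injective on $\cE^+$, and hence bijective on $\cA\cap\cE^+$. So the equation $(SY)_+=-S_+$ has exactly one solution in $\cE^+$, and it lies in $\cA$. This solution is $Y=S''^{-1}-1$.
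\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
\emph{Step 1: close returns.} Fix a set $\Omega$ of positive measure satisfying Lemmas~\ref{lem:few} and~\ref{lem:spread}. Apply Lemma~\ref{lem:few} to lifts of finitely many small balls covering $X$. We obtain a nondecreasing sequence $C_N\to\infty$, with $C_{N+1}\le2C_N$, and partitions $\cZ_N$ of $\Omega$ into $e^{o(N)}$ sets, such that
\begin{equation}\label{eqn:cell}
y'\in\cZ_N(y)\ \Longrightarrow\ y'=by\ \text{ with } b\in\cB_0,\ d(bV,V)\le e^{-C_NN}.
\end{equation}

For almost every $x$ there is a sequence $\epsilon_N\to0$, with $\epsilon_NN\to\infty$, such that the following hold for large $N$.
\begin{itemize}
\item[(i)] Each subinterval of $[0,N]$ of length $\epsilon_NN$ contains an integer $t$ with $a^tx\in\Omega$.
\item[(ii)] If $0\le t<t'\le N$ are integers and $a^tx,a^{t'}x\in\Omega$, then
$$\mu^\xi_{a^tx}\big(\cZ_N(a^tx)\cap a^{t-t'}\cZ_N(a^{t'}x)\big)\ge e^{-\epsilon_NN}.$$
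\end{itemize}
Here (i) follows from the ergodic theorem. For given $t$ and $t'$, the quantity in (ii) is less than $N^{-4}(\#\cZ_N)^{-2}$ only on a set of measure at most $N^{-4}$. So (ii) follows from the Borel--Cantelli lemma. Fix such a point $x=g\Gamma$. From now on most objects depend on $N$, and implied constants do not.

\smallskip
\emph{Step 2: a stable algebra.} For real $t$ and $M>0$, let $\Lambda(t,M)$ be the finite set of $\gamma\in G$ with
$$\gamma x=x,\qquad\|\Ad(g_t\gamma g_{-t})\|\le e^{5\lmax M},\qquad d(\gamma V,V)\le e^{-C_NN/2}.$$
Let $\cA(t,M)$ be the unital algebra generated by $\rho(\Lambda(t,M))$. Note that $\cA(t',M')\subset\cA(t,M)$ whenever $M'+|t'-t|\le M$.

Let $R_N\to\infty$, and start with $(t_0,M)=(N/2,N/2)$. If $\cA(t,M/R_N)\ne\cA(t_0,M)$ for some $t$ with $|t-t_0|\le M/2$, replace $(t_0,M)$ by $(t,M/R_N)$. The dimension drops at each replacement, so there are at most $(\dim W)^2$ of them. At the end, with $m=M/R_N$, we have $[t_0-M,t_0+M]\subset[0,N]$ and
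$$\cA(t,m)=\cA(t_0,M)\qquad\text{for }|t-t_0|\le M/2 .$$
We take $R_N$ to grow so slowly that $m/(\epsilon_NN)\to\infty$. For $t$ in this range put
$$\cA_t=\rho(g_t)\cA(t_0,M)\rho(g_{-t}),\qquad\fm_t=\{Y\in\fg:d\rho(Y)\in\cA_t\}.$$

Write $g_tx=f_t\Gamma$ with $f_t$ in a fixed compact set. After conjugation by $f_t^{-1}$, the algebra $\cA_t$ is generated by elements of $\Gamma$ at distance $O(m)$ from $e$. These have word length $O(m)$, since $\Gamma$ is uniform. Products of boundedly many of them form a basis. Thus $\cA_t$ and $\fm_t$, conjugated by $f_t^{-1}$, have bases over $\Bbbk$ of height $O(m)$. By Liouville's inequality every nonzero minor or Gram determinant of these bases has absolute value $e^{O(m)}$, bounded on both sides. This has two consequences.

First, a unit vector of $\cA_t$ is a combination of the basis with coefficients at most $e^{O(m)}$. So it is within $e^{-C_NN/2+O(N)}$ of an endomorphism preserving $V^+$ and $V^-$. In particular
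\begin{equation}\label{eqn:near}
{\rm dist}(Y,\fs)\le e^{-C_NN/2+O(N)}\|Y\|\qquad(Y\in\fm_t).
\end{equation}

Second, by Lemma~\ref{lem:reductive} there is a projection $\Pi_t$ of $\End W$ onto $\cA_t$ that is orthogonal for the trace form, and $\|\Pi_t\|\le e^{O(m)}$. The component of $\Pi_t$ of weight $\chi$ is proportional to $e^{\chi t}$. Using the bound at $t=t_0\pm M/2$ we find $c'>0$ such that
\begin{equation}\label{eqn:flat}
\|(\Pi_t)_\chi\|\le e^{-c'M+O(m)}\qquad(\chi\ne0,\ |t-t_0|\le M/4).
\end{equation}

By (i) we can now fix integers $t\in[t_0,t_0+m]$ and $s\in[m,2m]$ such that $y=a^tx$ and $a^sy$ lie in $\Omega$.

\smallskip
\emph{Step 3: passing to a limit.} It is convenient to make these approximate statements exact, using Robinson's field of asymptotic numbers. Fix a nonprincipal ultrafilter $\omega$ on the indices $N$. Statements about sequences are meant for $\omega$-almost all $N$. A complex sequence is \emph{moderate} if it is bounded by $e^{Cm}$ for some $C$, and \emph{negligible} if it is bounded by $e^{-Cm}$ for every $C$. The moderate sequences modulo the negligible ones form a field $\F\supset\C$. The sequences of algebraic numbers of bounded degree and height $O(m)$ form an algebraically closed field $\A$. By Liouville's inequality $\A$ embeds in $\F$.

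A sequence of subspaces of a fixed vector space defines, through orthonormal bases, a subspace over $\F$ of the same dimension. Let $\cA$ and $\fm$ be the algebras over $\F$ defined by $\cA_t$ and $\fm_t$. After conjugation by $f_t^{-1}$ they come from $\A$ by extension of scalars. Hence we still have $\fm=\{Y\in\fg_\F:d\rho(Y)\in\cA\}$, and the Killing form of $\fg_\F$ is still nondegenerate on $\fm$. By \eqref{eqn:near}, $\fm\subset\fs_\F$. Since $M/m\to\infty$, \eqref{eqn:flat} shows that $\cA$ is graded, and so is $\fm$. Put $\fm^\pm=\fm\cap\fh^\pm_\F$. By \eqref{eqn:stab}, $\fm^\pm\subset\fp^\pm_\F$.

\smallskip
\emph{Step 4: we have $\fm^+=\fp^+_\F$.} Suppose not. Since $\fp^+_\F$ is nilpotent, the graded subspace $\fm^++[\fp^+_\F,\fp^+_\F]$ is proper. So $\fm^+$ is annihilated by a functional $\ell$ represented by a sequence $\ell_N\in\mathcal L$ of some fixed weight $\chi$. Because $e^{-\epsilon_NN}>e^{-cm}$, property (ii) and Lemma~\ref{lem:spread} give $u\in P^+\cap B^+(1)$ with
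\begin{equation}\label{eqn:partner}
uy\in\cZ_N(y),\qquad a^suy\in\cZ_N(a^sy),\qquad|\ell_N(\log u)|>e^{-\chi m/2}.
\end{equation}

By \eqref{eqn:cell}, $d(uV,V)\le e^{-C_NN}$. Also $a^sy=ba^suy$ with $b=b^-b^0b^+\in\cB_0$ and $d(bV,V)\le e^{-C_NN}$. So the element
$$\gamma=a^{-s}ba^su$$
fixes $y$ and satisfies $\|\Ad\gamma\|=O(e^{4\lmax m})$. As $aV=V$, its conjugate $a^{-t}\gamma a^t$ moves $V$ by at most $e^{-C_NN+O(N)}$. Therefore $a^{-t}\gamma a^t\in\Lambda(t,m)$ and $\rho(\gamma)\in\cA_t$.

Now $\gamma\in H^-H^0u'u$, where $u'=a^{-s}b^+a^s\in B^+_s$, and all factors and their inverses are moderate. Lemma~\ref{lem:LU} over $\F$ gives $\rho(u'u)\in\cA$. The logarithm of a unipotent matrix is a polynomial in it, so $\log(u'u)\in\fm^+$. It follows that $u'\in P^+(\F)$ and $\ell(\log u)=-\ell(\log u')$ in $\F$. But the component of $\log u'$ of weight $\chi$ has norm at most $e^{-\chi m}$. This contradicts \eqref{eqn:partner}.

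\smallskip
\emph{Step 5: the algebra $\fl$ is semisimple.} The Killing form pairs $\fm^+$ with $\fm^-$ nondegenerately. So $\dim\fm^-=\dim\fp^+$, and \eqref{eqn:wlog} gives $\fm^-=\fp^-_\F$. Since $\fm\subset\fs_\F$, equality holds in \eqref{eqn:stab}. In a graded Lie algebra the nonzero weight spaces generate an ideal. Thus $\fl$ is an ideal of $\fs$ with $\fl\cap\fh^\pm=\fp^\pm$, and $\fl_\F$ is an ideal of $\fm$.

The algebra $\fm$ has a nondegenerate trace form, so it is reductive. A central element of nonzero weight acts nilpotently on $\fg_\F$ and commutes with $\fm$. So it lies in the kernel of the form and is zero. Hence $\fl_\F$ is an ideal of the semisimple algebra $[\fm,\fm]$, and $\fl$ is semisimple.

\smallskip
\emph{Step 6: algebraic approximations.} Extending scalars from the algebraically closed field $\A$ creates no new ideals in a semisimple Lie algebra. So $\fl_\F$ is represented by a sequence of ideals $\fn_N$ of $[\fm_t,\fm_t]_\C$ for which $\Ad(f_t^{-1})\fn_N$ has height $O(m)$. Its degree is at most $k_0=2^{\dim G}[\Bbbk:\mathbb Q]$, since Galois conjugation over $\Bbbk$ permutes the ideals. Along $\omega$ we have $\fn_N\to\fl_\C$. We now improve the rate.

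Write $\fs=\fl\oplus\mathfrak z$ as a sum of ideals, and choose a linear complement $\mathfrak r$ of $\fs$ in $\fg$. Then $\fn_N$ is the graph of $\phi+\psi$, where $\phi:\fl_\C\to\mathfrak z_\C$ and $\psi:\fl_\C\to\mathfrak r_\C$ tend to $0$. By \eqref{eqn:near}, $\|\psi\|\le e^{-C_NN/2+O(N)}$. Since $\fn_N$ is a subalgebra,
$$\phi([Y,Y'])=[\phi Y,\phi Y']+O(\|\psi\|)$$
for unit vectors $Y,Y'\in\fl_\C$. As $\fl=[\fl,\fl]$, this gives $\|\phi\|=O(\|\phi\|^2+\|\psi\|)$, and so $\|\phi\|=O(\|\psi\|)$.

Put $\fn_N'=\Ad(g^{-1}a^{-t})\fn_N$. The element $g^{-1}a^{-t}f_t$ lies in $\Gamma$ and has word length $O(N)$, and $a$ normalizes $\fl$. Hence for $\omega$-almost all $N$ the subspace $\fn_N'$ satisfies
\begin{equation}\label{eqn:approx}
\deg\fn_N'\le k_0,\quad{\rm height}(\fn_N')\le N\sqrt{C_N},\quad d\big(\fn_N',\Ad(g^{-1})\fl_\C\big)\le e^{-C_NN/3}.
\end{equation}
These conditions do not involve $\omega$, which was arbitrary. So a subspace satisfying \eqref{eqn:approx} exists for every large $N$.

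\smallskip
\emph{Step 7: conclusion.} If $\fn_N'\ne\fn'_{N+1}$, then by Liouville's inequality their distance is at least $e^{-O(N\sqrt{C_N})}$. For large $N$ this contradicts \eqref{eqn:approx}. So the sequence $\fn_N'$ is eventually constant, and its limit $\Ad(g^{-1})\fl_\C$ is defined over $\overline{\mathbb Q}$.

This holds for almost every $g$, and there are only countably many such subspaces. Hence $\mu$ is carried by countably many orbits of $N_G(\fl)$. Each of them is $a$-invariant, so by ergodicity one of them has full measure.
\end{proof}

\end{document}
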